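\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remk}[teo]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Typical fibered hyperbolic 3-manifolds]{Typical Fibered Hyperbolic 3-Manifolds.\\ The Benjamini--Schramm Limit in Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K32; 30F60; 32G15; 37D40}

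\begin{abstract}
Let $\phi$ be a pseudo-Anosov class of a closed surface of genus $g$, and $M_\phi$ its hyperbolic mapping torus. We choose $\phi$ uniformly among the conjugacy classes of stretch factor at most $e^L$, and show that $M_\phi$ converges to $\HH^3$ in the Benjamini--Schramm sense when $L$ and then $g$ tend to infinity. This is a three-dimensional counterpart of the local convergence of random regular graphs and of random hyperbolic surfaces to their universal covers. The proof rests on an inequality, valid in every dimension $d\geq 3$, which bounds the volume of the thin part of a closed hyperbolic manifold in terms of any other metric with bounded local geometry. We also compare the Masur--Veech and Weil--Petersson measures on moduli space up to a factor exponential in $g$. Finally, by means of the renormalized volume we obtain a lower bound for the volume of a typical mapping torus which is linear in the genus.
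\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$, and $\phi$ a pseudo-Anosov mapping class of $\Sigma_g$. By Thurston's theorem the mapping torus $M_\phi$ carries a hyperbolic metric. In this paper we determine the geometry of $M_\phi$ near a typical point, when $\phi$ is typical and $g$ is large. We find that it is the geometry of $\HH^3$, on balls of any prescribed radius.

Given a closed Riemannian manifold $N$, denote by $N_{<R}$ the set of points through which passes a non-contractible loop of length less than $R$. A sequence of closed hyperbolic $d$-manifolds $M_n$ \emph{converges to $\HH^d$ in the Benjamini--Schramm sense} if $\vol((M_n)_{<R})/\vol(M_n)\to 0$ for every $R>0$ (see \cite{7s}).

Our motivation comes from the theory of random manifolds. Random regular graphs converge locally to the regular tree \cite{Bol}. Random hyperbolic surfaces of large genus converge to $\HH^2$, in the models of Brooks--Makover \cite{BM} and of Mirzakhani \cite{Mir13,Monk}. Bowen--Rafi--Vallejos \cite{BRV} have announced that random translation surfaces, with their flat metrics, have a simply connected limit as well.

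In dimension three the standard models are the random Heegaard splittings and mapping tori of Dunfield--Thurston \cite{DT}. They depend on two parameters, the genus and the complexity of the gluing map. In fixed genus they are hyperbolic by work of Maher (see \cite{Ma} for mapping tori), and Viaggi \cite{Vi} proved a law of large numbers for their volumes. However, as Petri--Raimbault emphasize in \cite[Section 1]{PR}, in fixed genus one does not get convergence to $\HH^3$, and the known asymptotic results mostly leave aside the regime where the genus grows too. For mapping tori the obstruction is that the injectivity radius is bounded above in terms of $g$ \cite{Ca}. Rivin \cite{Riv} studied large genus experimentally. The random manifolds with boundary introduced in \cite{PR} converge to a tree of ideal octahedra, and not to $\HH^3$. Sequences converging to $\HH^3$ can be produced by taking covers, or by the special constructions of Brock--Dunfield \cite{BD}, but these do not address typical manifolds.

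So the problem is whether the theorems on graphs and surfaces have an analogue for typical 3-manifolds when the genus is allowed to grow. We solve it for fibered manifolds, ordered by the stretch factor $\lambda(\phi)$ of the monodromy. Put $L_\phi=\log\lambda(\phi)$, and denote by $\Pp_g(L)$ the finite set of conjugacy classes of pseudo-Anosov classes of $\Sigma_g$ with $L_\phi\leq L$. A property holds for a \emph{typical} $\phi$ of genus $g$ if the proportion of elements of $\Pp_g(L)$ satisfying it tends to $1$ as $L\to\infty$. We prove (see Section \ref{sec:appl}):

\begin{teo}\label{main}
For every $R,\e>0$ there is $g_0$ such that, for all $g\geq g_0$, a typical pseudo-Anosov class $\phi$ of genus $g$ satisfies
\[
\vol\big((M_\phi)_{<R}\big)\leq \e\vol(M_\phi).
\]
\end{teo}

The main difficulty is that the usual bi-Lipschitz models of $M_\phi$ have constants depending on the genus. We use no such model. In Section \ref{sec:thin} we compare a hyperbolic metric with an arbitrary second metric by integral geometry. The second metric is only required to be \emph{$A$-tame}, a local condition satisfied after rescaling by every metric whose universal cover has bounded geometry (see Definition \ref{deftame}). We show:

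\begin{teo}\label{introthin}
Let $M$ be a closed oriented hyperbolic manifold of dimension $d\geq 3$, and $N$ the same manifold with an $A$-tame metric. For every $R>0$ and every integer $k\geq 1$ we have
\[
\vol(M_{<R})\leq C\Big(\frac{\vol(N)}{k}+\vol(N_{<4k+12})\Big),
\]
where $C$ depends only on $d$, $A$ and $R$.
\end{teo}

This may be seen as a local form of Gromov's inequality between the hyperbolic volume and the volume of other metrics \cite{Gr}. Like the latter, it relies on the Gromov--Thurston bound for the volume of geodesic simplices. In Section \ref{sec:tori} we apply it to a metric on $M_\phi$ built from the hyperbolic surfaces along the Teichm\"uller axis of $\phi$.

Section \ref{sec:MV} deals with these surfaces. For typical $\phi$ they are distributed according to the projection $\nu_g$ of the Masur--Veech probability measure to the moduli space $\Mm_g$. Denote by $\PP_g$ the Weil--Petersson probability measure. We obtain (see Theorem \ref{compare} and Corollary \ref{BS2}):

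\begin{teo}\label{introMV}
There is a universal constant $C$ such that $\nu_g(\mathcal E)\leq C^g\,\PP_g(\mathcal E)^{1/6}$ for every Borel set $\mathcal E\subset \Mm_g$. Moreover, for every $K,\e>0$ there is $\delta>0$ such that $\nu_g\{X:\area(X_{<K})\geq \e g\}\leq g^{-\delta g}$ for all large $g$.
\end{teo}

These two results bound the volume of the thin part of $M_\phi$ by a small multiple of $gL_\phi$. In Section \ref{sec:vol} we prepare the matching lower bound for the total volume, which is completed in Proposition \ref{typvol}: a typical $\phi$ satisfies $\vol(M_\phi)\geq c\,gL_\phi$, with $c>0$ universal. An upper bound of this order, valid for every $\phi$, is due to Kojima--McShane \cite{KM}.

We note that our method gives no estimate of how large $L$ must be in terms of $g$. We do not treat Heegaard splittings, nor monodromies sampled by a random walk. We know of no earlier proof of convergence to $\HH^3$ for 3-manifolds counted in either of these ways or in ours.

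\section{Thin parts of hyperbolic manifolds}\label{sec:thin}

\subsection{Notations}
In this section $M=\Gamma\backslash\HH^d$ is a closed oriented hyperbolic manifold, $d\geq 3$, and $\pi\colon\HH^d\to M$ is the covering map. We denote by $N$ the same manifold with another continuous Riemannian metric, and by $\tilde N$ its universal cover. Balls are open. For $x\in\tilde N$ put
\[
s(x)=\min_{\gamma\in\Gamma\setminus\{1\}}\operatorname{dist}(x,\gamma x).
\]
This function is $2$-Lipschitz and descends to $N$, and $N_{<R}=\{s<R\}$.

\begin{defi}\label{deftame}
Let $A\geq 1$. The metric of $N$ is \emph{$A$-tame} if for every $x\in\tilde N$:
\begin{enumerate}
\item[(T1)] $\vol B(x,1)\geq 1/A$ and $\vol B(x,6)\leq A$;
\item[(T2)] the elements of $\Gamma$ which move $x$ by less than $12$ generate a cyclic group, possibly trivial.
\end{enumerate}
\end{defi}

For instance, suppose that $N$ has sectional curvatures in $[-1,1]$ and that $\tilde N$ has injectivity radius at least $1$. Virtually nilpotent subgroups of $\Gamma$ are cyclic. So by the Margulis lemma $N$ becomes $A$-tame after rescaling, with $A$ and the scale depending only on $d$. No lower bound on the injectivity radius of $N$ or $M$ is needed.

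\subsection{A measure on short loops}
Denote by $b_d$ the volume of a unit ball of $\HH^d$.

\begin{lem}\label{loops}
For every $R>0$ there is a family of non-contractible loops in $M$, endowed with a measure $\mathfrak m$ of total mass $b_d\vol(M_{<R})$, with the following property. If $H\subset\HH^d$ is the convex hull of at most $D$ points, then
\[
\mathfrak m\{\alpha:\alpha\cap\pi(H)\neq\varnothing\}\leq C(d,R,D).
\]
If $H$ is a geodesic segment or a point, this measure is zero.
\end{lem}

\begin{proof}
Let $\Omega\subset\HH^d$ be a Borel set that $\pi$ maps bijectively onto $M_{<R}$. For $x\in\Omega$ choose, in a Borel way, $\gamma_x\neq 1$ moving $x$ by less than $R$. To $x\in\Omega$ and $y\in B(x,1)$ associate the projection of the path $[x,y]\cup[y,\gamma_xx]$. It is a non-contractible loop. Let $\mathfrak m$ be the measure $\vol\otimes\vol$ on these pairs $(x,y)$.

The loop is the union of the projections of $[x,y]$ and $[x,\gamma_x^{-1}y]$, two segments issuing from $x$ of length less than $R+1$. For fixed $x$ the map $y\mapsto\gamma_x^{-1}y$ preserves volume. Since the translates of $\Omega$ are disjoint, the measure to be estimated is at most
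\begin{equation}\label{segments}
2\,(\vol\otimes\vol)\big\{(x,y)\in\HH^d\times\HH^d:\ \operatorname{dist}(x,y)<R+1,\ [x,y]\cap H\neq\varnothing\big\}.
\end{equation}
If $H$ lies in a line and $x$ does not, then $y$ is confined to a $2$-plane. As $d\geq3$, \eqref{segments} vanishes in this case.

In general, by Carath\'eodory's theorem $H$ is a union of at most $D^{d+1}$ geodesic $d$-simplices, possibly degenerate. A segment meeting such a simplex either starts in it or meets one of its facets. The pairs of the first kind have measure at most $C(d,R)$ times the volume of the simplex. For the second kind use polar coordinates $y=\exp_x(rv)$. By Santal\'o's formula, the unit vectors $v$ whose geodesic meets a given facet before time $R+1$ have Liouville measure at most $C(d)(R+1)$ times the $(d-1)$-volume of the facet. Finally, geodesic simplices of dimensions $d$ and $d-1\geq 2$ have volume bounded in terms of $d$. This proves the lemma.
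\end{proof}

\begin{lem}\label{degree}
Let $f\colon N\to M$ be a continuous map of degree one, and $\alpha$ a non-contractible loop in $M$. Every open set $U\subset N$ containing $f^{-1}(\alpha)$ contains a loop which is not contractible in $N$.
\end{lem}

\begin{proof}
The compact set $f(N\setminus U)$ is disjoint from $\alpha$, and this persists under small perturbations. So we can assume that $\alpha$ is smooth and embedded, and that $f$ is smooth and transverse to $\alpha$. Then $f^{-1}(\alpha)$ is a closed oriented $1$-manifold, mapped to $\alpha$ with degree one. One of its components is mapped with degree $n\neq 0$. It is not contractible, because its image is homotopic to $\alpha^n$ and $\Gamma$ has no torsion.
\end{proof}

\subsection{The thin part inequality}

\begin{proof}[Proof of Theorem \ref{introthin}]
Choose a maximal subset $\bar P\subset N$ whose points are at mutual distances at least $2$. The balls of radius $2$ centered on $\bar P$ cover $N$. Let $P\subset\tilde N$ be the preimage of $\bar P$, and write $\bar p$ for the image of $p\in P$. Call $p$ and $\bar p$ \emph{thick} if $s(p)\geq 2$, and \emph{thin} otherwise.

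First we construct a map $N\to M$. If $p$ is thin, by (T2) the nontrivial elements moving $p$ by less than $2$ have a common axis in $\HH^d$. The group $\Gamma$ acts freely on $P$, so there is an equivariant map $F\colon P\to\HH^d$ sending each thin point to a point of its axis. View $\HH^d$ as the hyperboloid in Minkowski space. For $x\in\tilde N$ let $\tilde f(x)$ be the point of $\HH^d$ proportional to the locally finite sum
\[
\sum_{p\in P}\max\big(0,3-\operatorname{dist}(x,p)\big)F(p).
\]
The map $\tilde f$ is continuous and equivariant. Hence it induces a map $f\colon N\to M$ homotopic to the identity. For every $p\in P$ we have
\begin{equation}\label{hull}
\tilde f(B(p,2))\subset H_p,\qquad\text{where $H_p$ is the convex hull of $F(P\cap B(p,5))$.}
\end{equation}

The thick points of $P$ are at mutual distances at least $2$. By (T1) at most $A^2$ of them lie in $B(p,5)$. If $p'\in B(p,5)$ is thin, the elements moving $p'$ by less than $2$ move $p$ by less than $12$. By (T2), all the thin points of $B(p,5)$ therefore have the same axis. It follows that $H_p$ is the convex hull of at most $A^2+2$ points. Call $\bar p$ \emph{active} if $B(p,5)$ contains a thick point of $P$. If $\bar p$ is not active, $H_p$ is a segment or a point.

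Next we count the active points. The unit balls centered at the thick points of $\bar P$ are embedded and disjoint, and each has volume at least $1/A$. By (T1), at most $A^2$ points of $\bar P$ lie at distance less than $5$ from a given point. Since $s$ is $2$-Lipschitz we get
\begin{equation}\label{active}
\#\{\bar p\text{ active}\}\leq A^3\vol(N),\qquad
\#\{\bar p\text{ active}:s(\bar p)<4k\}\leq A^3\vol(N_{<4k+12}).
\end{equation}

Now let $\alpha$ be a loop of the family of Lemma \ref{loops}, and put $I(\alpha)=\{\bar p\in\bar P:\alpha\cap\pi(H_p)\neq\varnothing\}$. By \eqref{hull} the balls $B(\bar p,2)$, $\bar p\in I(\alpha)$, cover $f^{-1}(\alpha)$. By Lemma \ref{degree} their union contains a non-contractible loop. Lifting it we find a sequence $p_0,\dots,p_j$ in $P$, lying over $I(\alpha)$, with consecutive terms at distance less than $4$, and with $p_j\neq p_0$ and $\bar p_j=\bar p_0$. Take such a sequence with $j$ minimal. Then $\bar p_0,\dots,\bar p_{j-1}$ are distinct, whence $s(\bar p_0)<4\,\#I(\alpha)$. Therefore
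\[
1\leq\frac{\#I(\alpha)}{k}+\#\{\bar p\in I(\alpha):s(\bar p)<4k\}.
\]
Integrate this inequality with respect to $\mathfrak m$. By Lemma \ref{loops}, the set of loops $\alpha$ with $\bar p\in I(\alpha)$ has measure at most $C(d,R,A^2+2)$, and measure zero if $\bar p$ is not active. The result follows from \eqref{active}.
\end{proof}

\begin{cor}
Let $M_n$ be closed oriented hyperbolic $d$-manifolds, $d\geq3$, with $A$-tame metrics $N_n$ such that $\vol(N_n)/\vol(M_n)$ is bounded. If $\vol((N_n)_{<K})/\vol(N_n)\to 0$ for every $K$, then $M_n$ converges to $\HH^d$ in the Benjamini--Schramm sense.
\end{cor}

\begin{proof}
Divide the inequality of Theorem \ref{introthin} by $\vol(M_n)$, and let $n$ and then $k$ tend to infinity.
\end{proof}

\section{The case of mapping tori}\label{sec:tori}

From now on $C$ and $c$ denote positive universal constants, which may change from line to line. A dependence on other parameters is shown by a subscript.

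Denote by $\Tt_g$ the Teichm\"uller space, by $Q^1\Mm_g$ the moduli space of unit area holomorphic quadratic differentials, and by $a_t$ the Teichm\"uller flow. We write $X_t(q)$ for the hyperbolic surface underlying $a_tq$, and view functions on $\Mm_g$ as functions on $Q^1\Mm_g$. A pseudo-Anosov class $\phi$ translates its axis in $\Tt_g$ by $L_\phi$. It determines a closed orbit of $a_t$, and we denote by $\mu_\phi$ the invariant probability measure on this orbit.

We will use the following theorem of Douady--Earle \cite{DE}. There is a universal constant $\Lambda\geq1$ such that any two points of $\Tt_g$ at Teichm\"uller distance at most $1$ are related by a diffeomorphism, compatible with the markings, which is $\Lambda$-bi-Lipschitz for the hyperbolic metrics.

\begin{prop}\label{tori}
For every $R>0$ there is a constant $C_R$, and for every integer $k\geq1$ a constant $K=K(k)$, both independent of $g$, such that every pseudo-Anosov class with $L_\phi\geq K$ satisfies
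\[
\vol\big((M_\phi)_{<R}\big)\leq C_R\,L_\phi\Big(\frac gk+\int\area(X_{<K})\,d\mu_\phi\Big).
\]
\end{prop}

\begin{proof}
Assume $L_\phi\geq1$, and put $n=\lceil L_\phi\rceil$, $\delta=L_\phi/n\in[1/2,1]$. Fix $q$ on the closed orbit and $\tau\in[0,\delta]$. Let $Y_j=X_{\tau+j\delta}(q)$, $j\in\mathbb Z$, with hyperbolic metric $\sigma_j$. Choose $\Lambda$-bi-Lipschitz diffeomorphisms $f_j\colon Y_j\to Y_{j+1}$ as above, $n$-periodic in $j$. Gluing the blocks $Y_j\times[j,j+1]$ by the maps $f_j$ gives the infinite cyclic cover of $M_\phi$. On the $j$-th block put the metric
\[
h=(j+1-t)\,\sigma_j+(t-j)\,f_j^*\sigma_{j+1}+dt^2.
\]
This defines a continuous metric $h$ on $M_\phi$.

Identify the cyclic cover with $Y_j\times\mathbb R$ by composing the gluing maps. For every integer $r\geq1$, the metric $h$ is $\Lambda^{r+1}$-bi-Lipschitz to $\sigma_j+dt^2$ on $Y_j\times[j-r,j+1+r]$. Suppose that $r\leq n$. A loop of $h$-length less than $r$ based at a point $(x,t)$ of the $j$-th block lifts to a closed loop in this region. Hence its class is represented by a loop of $Y_j$ based at $x$, of length less than $\Lambda^{r+1}$ times the $h$-length of the given loop.

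Let $N$ be $(M_\phi,h)$ with lengths multiplied by $12\Lambda^2$. Take $r=1$ above. The bi-Lipschitz comparison gives (T1) with a universal $A$. Loops of length less than $12$ in $N$ give loops of length less than $1$ in $Y_j$, and those based at a given point generate a cyclic group by the collar theorem \cite[Chapter 4]{Bu}. This is (T2).

Now take $r=4k+12$ and $K=r\Lambda^{r+1}$. If $L_\phi\geq K$ then $r\leq n$, and we obtain
\[
\vol(N)\leq CgL_\phi,\qquad \vol(N_{<4k+12})\leq C\sum_{j=0}^{n-1}\area\big((Y_j)_{<K}\big).
\]
The mean of the last sum over $\tau\in[0,\delta]$ is $n\int\area(X_{<K})\,d\mu_\phi$, and $n\leq2L_\phi$. We conclude by Theorem \ref{introthin}.
\end{proof}

\section{The Masur--Veech measure in large genus}\label{sec:MV}

\subsection{Notations}
In this section $g\geq3$ and $m=3g-3$. Let $X\in\Mm_g$, with hyperbolic area element $dA$. Denote by $Q(X)\cong\mathbb C^m$ the space of holomorphic quadratic differentials, and by $|q|$ the pointwise hyperbolic norm of $q\in Q(X)$. The norms
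\[
\|q\|_1=\int_X|q|\,dA,\qquad\|q\|_2=\Big(\int_X|q|^2\,dA\Big)^{1/2}
\]
are dual to the Teichm\"uller and Weil--Petersson metrics respectively. We measure volumes in $Q(X)$ with the Euclidean structure $\|\cdot\|_2$. Put
\[
B_X=\{\|q\|_1\leq1\},\qquad B_X^0=\{\|q\|_2\leq(4\pi(g-1))^{-1/2}\},\qquad v(X)=\frac{\vol B_X}{\vol B^0_X}.
\]
By the Cauchy--Schwarz inequality $B^0_X\subset B_X$, so $v\geq1$.

Denote by $\mu_g$ the Masur--Veech probability measure on $Q^1\Mm_g$. It is invariant under rotations $q\mapsto e^{i\theta}q$, and invariant and ergodic under $a_t$ \cite{Mas82,Ve}. By \cite{Mas95,BKN} it is proportional to the cone measure of the canonical symplectic volume of the cotangent bundle. The latter is proportional to the product of the Weil--Petersson volume on the base and the Euclidean volume on the fibers. Hence
\begin{equation}\label{density}
d\nu_g=\frac{v}{\EE_g(v)}\,d\PP_g,
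\end{equation}
where $\EE_g$ is the Weil--Petersson expectation. Moreover, conditionally on $X$, the measure $\mu_g$ is the radial projection to $\partial B_X$ of the uniform measure on $B_X$.

\subsection{Short multicurves}
Let $V_{h,n}(x_1,\dots,x_n)$ be the Weil--Petersson volume of the moduli space of surfaces of genus $h$ with $n$ boundary geodesics of lengths $x_i$, and $V_{h,n}=V_{h,n}(0)$. We need the estimates
\begin{equation}\label{WPvol}
V_{h,n}(x)\leq e^{\sum x_i/2}\,V_{h,n},\qquad V_{h,n}\leq C^{h+n}(2h)!\,n!,\qquad V_{g,0}\geq c^g(2g)!.
\end{equation}
The first one is in \cite[Section 3]{Mir13}. The other two follow from the uniform bound $V_{h,n+1}\leq C(2h-2+n)V_{h,n}$ of \cite[Lemma 3.2]{Mir13}, and the asymptotics of $V_{h,0}$ in \cite{MZ}.

For $K\geq1$ and $1\leq k\leq m$ put
\[
S_{k,K}(X)=\sum_{\{\gamma_1,\dots,\gamma_k\}}\ \prod_{i=1}^k\ell(\gamma_i)^{-3/2},
\]
where the sum runs over the sets of $k$ disjoint simple closed geodesics of $X$, each of length less than $K$. The next bound is a counting argument at factorial scale, in the spirit of \cite{GPY}.

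\begin{prop}\label{multi}
We have $\EE_g(S_{k,K})\leq C_K^g\,g^{-k/3}$.
\end{prop}

\begin{proof}
Apply Mirzakhani's integration formula \cite{Mir07} to each mapping class group orbit of ordered $k$-tuples of disjoint curves. By the first inequality of \eqref{WPvol}, an orbit whose complementary pieces have types $(h_1,n_1),\dots,(h_r,n_r)$ contributes at most
\[
\frac{1}{k!\,V_{g,0}}\Big(\int_0^Kx^{-3/2}e^x\,x\,dx\Big)^k\prod_{j=1}^rV_{h_j,n_j}.
\]
Here $r\leq 2g-2$, $\sum n_j=2k$ and $\sum h_j=g-k+r-1$. An orbit is determined by the partition of the $2k$ sides of the curves according to the pieces they bound, and by the genera of the pieces. So the sum over orbits is at most the sum over $r$ and over the sequences $(h_j,n_j)_{j\leq r}$, with weights $(2k)!/(r!\prod n_j!)$. There are at most $C^g$ such sequences. By \eqref{WPvol} it remains to bound
\begin{equation}\label{factorials}
\frac{(2k)!}{k!\,r!\,(2g)!}\prod_{j=1}^r(2h_j)!.
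\end{equation}
For $0\leq i\leq6g$ we have $e^{-g}g^i\leq i!\leq6^{6g}g^i$. For $1\leq h\leq g$ we have $(2h)!\leq16^hg^{2h-2}$. Let $r_0$ be the number of pieces of genus zero, and $r_1=r-r_0$. Then \eqref{factorials} is at most $C^g$ times $g$ to the power
\[
k-r-2g+2(g-k+r-1)-2r_1=r_0-r_1-k-2.
\]
A piece of genus zero has at least three sides, so $r_0\leq2k/3$. This concludes the proof.
\end{proof}

\begin{lem}\label{disjoint}
If $X$ has a maximal family of disjoint simple closed geodesics of length less than $K$ with $k$ elements, then $\area(X_{<K})\leq C_Kk$.
\end{lem}

\begin{proof}
Let $x\in X_{<K}$. A shortest non-contractible loop at $x$ is simple, so it is homotopic to a simple closed geodesic $\gamma$ of length $\ell<K$. The formula for the displacement of a hyperbolic isometry shows that $x$ lies within distance $r$ of $\gamma$, where
\[
\cosh(r)\sinh(\ell/2)=\sinh(K/2).
\]
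This neighborhood of $\gamma$ has area at most $2\ell\sinh r\leq4\sinh(K/2)$. This accounts for the points $x$ such that $\gamma$ belongs to the family. Otherwise $\gamma$ crosses a member $\gamma'$ of the family, and the collar theorem gives $\sinh(\ell/2)\sinh(K/2)\geq1$. Then $r$ is bounded in terms of $K$, and so is the distance from $x$ to $\gamma'$. The result follows.
\end{proof}

\subsection{The unit ball of the Teichm\"uller cometric}
Let $q_1,\dots,q_m$ be an orthonormal basis of $Q(X)$. Consider the Bergman density
\[
b(x)=\sum_{i=1}^m|q_i(x)|^2=\max_{\|q\|_2=1}|q(x)|^2.
\]
It is positive, because the bicanonical system has no base point, and $\int_Xb\,dA=m$. The following lemma is a variant of Ball's estimate for the volume ratio of subspaces of $L^1$ \cite{Ball}. We give a direct proof.

\begin{lem}\label{entropy}
We have $\log v(X)\leq Cg+\int_Xb\log b\,dA$.
\end{lem}

\begin{proof}
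Put $\beta=\int b\log b\,dA$. For $\mathbf x=(x_1,\dots,x_m)\in X^m$ identify isometrically with $\mathbb C$ the fibers at the points $x_j$, and set $D(\mathbf x)=|\det(q_i(x_j))|^2$. By orthonormality $D/m!$ is a probability density on $X^m$, and each of its marginals is $b/m$. Denote by $\mathsf E$ the corresponding expectation. The relative entropy with respect to the product of the marginals is nonnegative, that is, $\mathsf E\log(D/m!)\geq\beta-m\log m$. Hence $\mathsf E\log D\geq\beta-m$.

Define $T_{\mathbf x}\colon Q(X)\to\mathbb C^m$ by $T_{\mathbf x}q=(q(x_j)/b(x_j))_j$. Its real Jacobian is $J=D\prod_jb(x_j)^{-2}$. Writing $|\cdot|_1$ for the sum of the moduli of the coordinates, we have
\[
\mathsf E\log J\geq-\beta-m,\qquad\mathsf E\,|T_{\mathbf x}q|_1=\|q\|_1.
\]
When $J\neq0$, a change of variables and Jensen's inequality give
\[
\Big(\frac{2\pi}{m^2}\Big)^m=J\int_{Q(X)}e^{-m|T_{\mathbf x}q|_1}dq\geq J\,\vol(B_X)\exp\Big(-\frac{m}{\vol B_X}\int_{B_X}|T_{\mathbf x}q|_1\,dq\Big).
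\]
Taking logarithms and then expectations, we get $\log\vol B_X\leq m\log(2\pi/m^2)+2m+\beta$. On the other hand $\vol B^0_X=(3/4m)^m/m!\geq(3/4m^2)^m$. The lemma follows.
\end{proof}

\begin{lem}\label{collar}
We have $\int_Xb\log b\,dA\leq Cg+\frac54\sum_\gamma\log(1/\ell(\gamma))$, where the sum runs over the simple closed geodesics of length less than $1/2$.
\end{lem}

\begin{proof}
Let $\gamma$ be such a geodesic, of length $\ell$. Its annular cover is the quotient of the strip $\{z=x+iy:|y|<\pi/2\ell\}$ by $z\mapsto z+1$, with the metric $\rho|dz|$, where $\rho=\ell/\cos(\ell y)$. Put $\mathcal C_\gamma=\{\rho\leq1\}=\{|y|\leq y_1\}$. By the collar theorem the annuli $\mathcal C_\gamma$ are embedded in $X$ and disjoint, and the injectivity radius is at least $1/4$ outside their interiors. There the mean value inequality gives $|q|\leq C\|q\|_2$, that is, $b\leq C$.

Let $\|q\|_2=1$, and write $q=G(z)dz^2$ on $\mathcal C_\gamma$, with $G=\sum_{n}G_ne^{2\pi inz}$. Then $|q|=|G|\rho^{-2}$, and $|G|\leq C$ on $\partial\mathcal C_\gamma$. Put $\tau=y_1-|y|$. Cauchy's estimates for $\tau\geq1$, and the maximum principle for $\tau\leq 1$, give $|G-G_0|\leq Ce^{-2\pi\tau}$. Since $1/\rho$ is a $1$-Lipschitz function of $y$, we have $1/\rho\leq1+\tau$. Therefore $|G-G_0|\rho^{-2}\leq C$.

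Put $I=\int_{\mathcal C_\gamma}\rho^{-2}dx\,dy$ and $u=\rho^{-4}/I$, so that $\int_{\mathcal C_\gamma}u\,dA=1$. The annulus contains the region $|\ell y|\leq\pi/3$, whence $I\geq\ell^{-3}/2$ and $u\leq2/\ell$. By orthogonality of the Fourier modes $|G_0|^2I\leq1$. Thus $|q|\leq\sqrt u+C$, and on $\mathcal C_\gamma$ we have
\[
b\leq\tfrac54u+C\leq C/\ell,\qquad b\log b\leq\big(\tfrac54u+C\big)\max(0,\log b)\leq\tfrac54u\log(C/\ell)+Cb.
\]
Outside the annuli $b\log b\leq Cb$. We conclude by integrating, since $\int b\,dA=m$ and there are at most $m$ annuli.
\end{proof}

\subsection{Comparison with the Weil--Petersson measure}

\begin{teo}\label{compare}
We have $\EE_g(v^{6/5})\leq C^g$. Consequently $\nu_g(\mathcal E)\leq C^g\,\PP_g(\mathcal E)^{1/6}$ for every Borel set $\mathcal E\subset\Mm_g$.
\end{teo}

\begin{proof}
By Lemmas \ref{entropy} and \ref{collar},
\[
v^{6/5}\leq C^g\prod_{\ell(\gamma)<1/2}\ell(\gamma)^{-3/2}\leq C^g\Big(1+\sum_{k=1}^mS_{k,1}\Big).
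\]
So the first claim follows from Proposition \ref{multi}. The second follows from the first by H\"older's inequality, using \eqref{density} and $\EE_g(v)\geq1$.
\end{proof}

The same argument covers $g=2$, up to a change of the constant.

\begin{cor}\label{BS2}
For every $K\geq1$ and $\e>0$ there is $\delta>0$ such that $\nu_g\{\area(X_{<K})\geq\e g\}\leq g^{-\delta g}$ for all large $g$. In particular $\int\area(X_{<K})\,d\nu_g=o(g)$ as $g\to\infty$.
\end{cor}

\begin{proof}
By Lemma \ref{disjoint}, a surface with $\area(X_{<K})\geq\e g$ has $k=\lceil\e g/C_K\rceil$ disjoint simple closed geodesics of length less than $K$. If there is such a surface then $k\leq m$, and on it $S_{k,K}\geq K^{-3k/2}$. By Markov's inequality and Proposition \ref{multi}, these surfaces have Weil--Petersson probability at most $C_K^g\,g^{-k/3}$. Apply Theorem \ref{compare}. The last claim holds because $\area(X)=4\pi(g-1)$.
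\end{proof}

This proves Theorem \ref{introMV}. We will need a second consequence of Theorem \ref{compare}. For $q\in Q^1\Mm_g$, denote by $w(q)$ the Weil--Petersson norm of the velocity of $t\mapsto X_t(q)$ at $t=0$. We have $w^2\leq4\pi(g-1)$.

\begin{prop}\label{speed}
We have $\int w^2\,d\mu_g\geq c\,g$.
\end{prop}

\begin{proof}
The velocity is represented by the Beltrami differential $\bar q/|q|$. Viewed as a real linear form on $Q(X)$, it is the differential of $\|\cdot\|_1$ at $q$. So $w$, extended to $Q(X)\setminus\{0\}$ as a homogeneous function of degree $0$, is the length of the Euclidean gradient of $\|\cdot\|_1$. By the coarea formula, its integral over $B_X$ is the area of $\partial B_X$ divided by $2m$. Denote by $\omega$ the volume of the Euclidean unit ball of dimension $2m$. The isoperimetric inequality gives
\[
\frac1{\vol B_X}\int_{B_X}w\,dq\geq\Big(\frac{\omega}{\vol B_X}\Big)^{1/2m}=\sqrt{4\pi(g-1)}\;v(X)^{-1/2m}.
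\]
The left-hand side is the conditional expectation of $w$ given $X$. By \eqref{density} and Theorem \ref{compare} we have $\nu_g\{v\geq e^{tg}\}\leq e^{-tg/5}C^g$, which is at most $1/2$ for a suitable universal $t$. Therefore $\int w\,d\mu_g\geq c\sqrt g$, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{The volume of mapping tori}\label{sec:vol}

\subsection{Renormalized volume}
For $X,Y\in\Tt_g$ denote by $\Vv(X,Y)$ the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $X\sqcup\bar Y$. It is a smooth function, invariant under the diagonal action of the mapping class group. We will use the following facts.

\begin{enumerate}
\item[(V1)] The differential of $\Vv(\cdot,Y)$ at $X$ is a universal multiple of the real part of $\beta_X(Y)$, where $\beta_X\colon\Tt_g\to Q(X)$ is the Bers embedding \cite{TT,KS}. By Nehari's theorem $|\beta_X(Y)|\leq3/2$ everywhere on $X$.
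\item[(V2)] For every $Y$, the function $\Vv(\cdot,Y)$ is a K\"ahler potential of the Weil--Petersson metric, up to a universal positive factor \cite{McM,TT,KS}. Thus there is a universal $\kappa>0$ such that, on a holomorphic curve in $\Tt_g$ with a conformal metric, the Laplacian of $\Vv(\cdot,Y)$ is $\kappa$ times the squared Weil--Petersson norm of a unit tangent vector.
\item[(V3)] For every pseudo-Anosov class $\phi$ and every $X$, we have $\Vv(\phi^nX,X)/n\to\vol(M_\phi)$. This is proved for the volume of the convex core in \cite{KM,BB} (see also \cite[Proposition 3]{Vi}), and the two volumes differ by a bounded amount \cite{Sch}.
\item[(V4)] If $Y_n$ converges in the Thurston compactification to a filling and uniquely ergodic lamination $[\xi]$, then $\beta_X(Y_n)$ converges, and the limit depends only on $X$ and $[\xi]$. Indeed, every accumulation point has the support of $\xi$ as ending lamination \cite[Theorem 6.1]{Br}, and is determined by the ending lamination theorem \cite{BCM}. See also \cite[Section 4]{Masai}.
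\end{enumerate}

\subsection{The drift along the Teichm\"uller flow}
For $t\geq0$ and $q\in Q^1\Mm_g$ set
\[
F_t(q)=\frac{d}{ds}\Big|_{s=0}\Vv\big(X_s(q),X_{-t}(q)\big),\qquad F_*(q)=\liminf_{(q',t)\to(q,\infty)}F_t(q').
\]
These expressions are computed on a lift of the geodesic to $\Tt_g$, and do not depend on the lift. By (V1) the functions $F_t$ are uniformly bounded for fixed $g$. So $F_*$ is bounded, and it is lower semicontinuous by construction.

\begin{lem}\label{periodic}
For every pseudo-Anosov class $\phi$ we have $\vol(M_\phi)\geq L_\phi\int F_*\,d\mu_\phi$.
\end{lem}

\begin{proof}
Take $q$ on the closed orbit of $\phi$. The derivative of $t\mapsto\Vv(X_t(q),X_0(q))$ is $F_t(a_tq)$. By (V3) and periodicity,
\[
\vol(M_\phi)=\lim_{n\to\infty}\int_0^{L_\phi}\frac1n\sum_{j=0}^{n-1}F_{t+jL_\phi}(a_tq)\,dt.
\]
The lower limit of the integrand is at least $F_*(a_tq)$. Apply Fatou's lemma.
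\end{proof}

\begin{lem}\label{ae}
For $\mu_g$-almost every $q$ we have $F_*(q)=\lim_{t\to\infty}F_t(q)$.
\end{lem}

\begin{proof}
We work with marked surfaces. Let $\xi(q)$ be the measured foliation of $q$ whose extremal length on $X_{-t}(q)$ is $e^{-2t}$. It depends continuously on $q$. For almost every $q$ it is filling and uniquely ergodic \cite{Mas82}. Fix such a $q$, let $q_n\to q$ and $t_n\to\infty$, and put $Y_n=X_{-t_n}(q_n)$.

The sequence $Y_n$ leaves every compact set. Let $[\eta]$ be an accumulation point in the Thurston boundary. Along a subsequence, the Liouville currents of $Y_n$ multiplied by scalars $c_n\to0$ converge to $\eta$ \cite{Bon}. The square of hyperbolic length is at most $4\pi(g-1)$ times extremal length, so $\ell_{Y_n}(\xi(q_n))\to0$. By continuity of the intersection number we get $i(\eta,\xi(q))=0$, whence $[\eta]=[\xi(q)]$. Thus $Y_n\to[\xi(q)]$.

By (V1) and (V4), the differentials of $\Vv(\cdot,Y_n)$ converge pointwise to a limit which depends only on $q$. By (V1) and (V2) the functions $\Vv(\cdot,Y_n)-\Vv(\cdot,Y_1)$ are pluriharmonic, with locally uniformly bounded differentials. So the convergence is locally uniform. It follows that $F_{t_n}(q_n)$ converges to a limit independent of the sequences $q_n$ and $t_n$.
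\end{proof}

The averaging over Teichm\"uller discs in the next proof is the one used by Kontsevich and Forni to compute sums of Lyapunov exponents \cite{Ko,Fo}.

\begin{prop}\label{drift}
We have $\int F_*\,d\mu_g=\frac\kappa2\int w^2\,d\mu_g$.
\end{prop}

\begin{proof}
Fix $q$. The points $X_t(e^{i\theta}q)$ form a holomorphic disc in $\Tt_g$, on which the Teichm\"uller metric is $dt^2+\frac14\sinh^2(2t)\,d\theta^2$. Consider the restriction of $\Vv(\cdot,X_0(q))$ to this disc. Its radial derivative is $F_t(a_te^{i\theta}q)$, and by (V2) its Laplacian is $\kappa\,w(a_te^{i\theta}q)^2$. Green's formula gives
\[
\sinh(2t)\int_0^{2\pi}F_t(a_te^{i\theta}q)\,d\theta=\kappa\int_0^t\!\!\int_0^{2\pi}w(a_se^{i\theta}q)^2\sinh(2s)\,d\theta\,ds.
\]
Integrate with respect to $\mu_g$, which is invariant under the flow and the rotations. We obtain
\[
\int F_t\,d\mu_g=\frac\kappa2\tanh(t)\int w^2\,d\mu_g.
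\]
The result follows from Lemma \ref{ae} and dominated convergence.
\end{proof}

\section{Applications to typical mapping tori}\label{sec:appl}

Eskin--Mirzakhani \cite{EM} proved that $\#\Pp_g(L)\sim e^{hL}/hL$, where $h=6g-6$. Hamenst\"adt \cite{Ham} proved that the Masur--Veech measure is obtained from the closed orbits of the principal stratum by Bowen's construction. Together these results give the equidistribution theorem
\begin{equation}\label{equi}
\frac1{\#\Pp_g(L)}\sum_{\phi\in\Pp_g(L)}\mu_\phi\longrightarrow\mu_g\qquad(L\to\infty),
\end{equation}
in the sense of weak convergence of probability measures on $Q^1\Mm_g$. It has the following standard consequence.

\begin{lem}\label{typical}
Let $G$ be a bounded lower semicontinuous function on $Q^1\Mm_g$, and $\eta>0$. A typical $\phi$ satisfies $\int G\,d\mu_\phi\geq\int G\,d\mu_g-\eta$.
\end{lem}

\begin{proof}
Since $G$ is an increasing limit of bounded continuous functions, we can assume it is continuous, and also that $\int G\,d\mu_g=0$. Put $G_T=\frac1T\int_0^TG\circ a_t\,dt$. By invariance $|\int G\,d\mu_\phi|\leq\int|G_T|\,d\mu_\phi$. By \eqref{equi}, the mean of the right-hand side over $\Pp_g(L)$ tends to $\int|G_T|\,d\mu_g$. By ergodicity this tends to $0$ as $T\to\infty$. So the mean of $|\int G\,d\mu_\phi|$ tends to $0$, and we conclude by Markov's inequality.
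\end{proof}

\begin{prop}\label{typvol}
There is a universal $c_0>0$ such that, for every $g\geq3$, a typical $\phi$ of genus $g$ satisfies $\vol(M_\phi)\geq c_0\,gL_\phi$.
\end{prop}

\begin{proof}
By Propositions \ref{drift} and \ref{speed} we have $\int F_*\,d\mu_g\geq cg$. Apply Lemma \ref{typical} to $G=F_*$ and $\eta=cg/2$, and then Lemma \ref{periodic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C_R$ be as in Proposition \ref{tori}. Choose $k$ with $3C_R/k\leq c_0\e$, and let $K=K(k)$. These choices do not depend on $g$. Denote by $s_X(x)$ the length of a shortest non-contractible loop of $X$ at $x$, and put
\[
\Theta(X)=\int_X\max\big(0,\min(1,K+1-s_X)\big)\,dA.
\]
This is a bounded continuous function on $\Mm_g$, and $\area(X_{<K})\leq\Theta(X)\leq\area(X_{<K+1})$. By Corollary \ref{BS2} there is $g_0\geq3$ such that $\int\Theta\,d\nu_g\leq g/k$ for all $g\geq g_0$.

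Fix $g\geq g_0$. By Lemma \ref{typical} applied to $-\Theta$, a typical $\phi$ satisfies $\int\Theta\,d\mu_\phi\leq2g/k$. It also satisfies $L_\phi\geq K$, since $\Pp_g(K)$ is finite. Then Propositions \ref{tori} and \ref{typvol} give, for a typical $\phi$,
\[
\vol\big((M_\phi)_{<R}\big)\leq\frac{3C_R}{k}\,gL_\phi\leq\e\,c_0\,gL_\phi\leq\e\vol(M_\phi).
\]
This concludes the proof.
\end{proof}

\begin{cor}
There are numbers $L_g$ with the following property. Let $\phi_g$ be uniformly distributed in $\Pp_g(L'_g)$, for any choice of $L'_g\geq L_g$. Then for every $R>0$ the ratio $\vol((M_{\phi_g})_{<R})/\vol(M_{\phi_g})$ tends to $0$ in probability as $g\to\infty$.
\end{cor}

\begin{proof}
By Theorem \ref{main} there are integers $n_g\to\infty$ such that, for all large $g$, its conclusion holds in genus $g$ with $R=n_g$ and $\e=1/n_g$. Choose $L_g$ so that the proportion of exceptions in $\Pp_g(L)$ is at most $1/g$ for every $L\geq L_g$.
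\end{proof}

\begin{remk}
The counting measure on $\Pp_g(L)$ was used only through \eqref{equi}. So the same conclusions hold for any way of sampling pseudo-Anosov classes for which $L_\phi\to\infty$ in probability and the expectation of $\mu_\phi$ converges weakly to $\mu_g$.
\end{remk}

\end{document}
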